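# Finite-time blow-up without symmetry in the fully parabolic chemotaxis–May–Nowak and Keller–Segel systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fully parabolic chemotaxis–May–Nowak system has solutions that blow up in finite time. This includes the original model with linear diffusion, in every smooth bounded planar domain and in three-dimensional balls. Together with known boundedness results, our theorem shows that for $n=2,3$ the critical diffusion exponent is $2-2/n$ in every smooth bounded domain. The method also applies to the fully parabolic Keller–Segel system. It gives finite-time blow-up in every smooth bounded planar domain for every mass above $4\pi$. It also gives finite-time blow-up in every smooth bounded domain of dimension $n\ge3$ when $2-\frac2{n-1}<m<2-\frac2n$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain with smooth boundary. We study the virus infection model

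$$
\begin{cases}u_t=\nabla\cdot(D(u)\nabla u)-\chi\nabla\cdot(u\nabla v)-u-uw+\varphi,\\ v_t=\Delta v-v+uw,\\ w_t=\Delta w-w+v,\end{cases}\tag{MN}
$$

and the Keller–Segel system

$$
u_t=\nabla\cdot(D(u)\nabla u-u\nabla v),\qquad v_t=\Delta v-v+u,\tag{KS}
$$

both with homogeneous Neumann conditions. Here $\chi>0$, and $\varphi\ge0$ is bounded and Hölder continuous. The model diffusivity is $D_m(s)=(1+s)^{m-1}$. Initial data are taken from
$$\mathcal X=\{f\in C^3(\overline\Omega): f>0,\ \partial_\nu f=0\}.$$

Each system has a unique positive classical solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\|u\|_\infty+\|w\|_\infty$, respectively $\|u\|_\infty$, is unbounded [22, 19]. We say that a solution *blows up before time $T$* if $T_{\max}<T$ and $\limsup_{t\nearrow T_{\max}}\|u(t)\|_\infty=\infty$.

### Previous results

**The May–Nowak system.** System (MN) with linear diffusion was introduced by Stancevic et al. [18], and singularities were observed numerically in [4]. For $D=D_m$, all solutions are known to be global and bounded in the following cases:

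- $n=2$ and $m>1$ (Wang–Wang [22]);
- $n=3$ and $m>4/3$ (Bai–Li–Liu [3]);
- $n\ge4$ and $m>1+n/4$ (Bai–Li–Liu–Luo [2]).

Blow-up has been proved only for radial solutions of the simplified system in which the equation for $v$ is elliptic [20, 22, 3]. Wang and Wang [22] call blow-up in the fully parabolic case "a great challenge", because no Lyapunov functional is available. They also ask whether (MN) and (KS) have the same critical exponent.

**The Keller–Segel system.** For $n=2$ and $D\equiv1$, solutions of mass below $4\pi$ are bounded [16]. For masses in $(4\pi,\infty)\setminus4\pi\mathbb N$, Horstmann and Wang [11] found unbounded solutions in simply connected domains, without deciding whether they blow up in finite or infinite time. For $D=D_m$, all solutions are bounded if $m>2-2/n$ [19, 12].

To my knowledge, the existing finite-time blow-up theorems for (KS) in smooth bounded domains of dimension $n\ge2$ concern radial solutions in balls. See Herrero–Velázquez [10], Mizoguchi–Winkler [14], Winkler [23], Cieślak–Stinner [7, 8], Cao–Fuest [5], and the recent preprint [24]. Nonradial blow-up is known for the parabolic–elliptic simplification [15].

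### New results

Put $D_*=D_{4/3}+D_{13/10}$. Then $D_*(s)\ge s^{1/3}$, and $D_*(s)/s^{1/3}\to1$ as $s\to\infty$.

**Theorem 1.** *Let $M,T>0$ and $w_0\in\mathcal X$. In each of the following cases there are $u_0,v_0\in\mathcal X$ with $\int_\Omega u_0=M$ such that the solution of (MN) blows up before time $T$.*

- *(a) $n=2$, $D\equiv1$, and $\chi M\max_{\partial\Omega}w_0>4\pi$.*
- *(b) $n=2$ and $D=D_m$ with $m<1$.*
- *(c) $n=3$ and $D=D_m$ with $1<m<4/3$.*
- *(d) $n=3$, $D=D_*$, and $M$ is sufficiently large.*
- *(e) $n=3$, $D=D_m$ with $m\le1$, $\Omega$ is a ball, and $w_0,\varphi$ are radial.*

*In (a)–(d) the domain is arbitrary, and blow-up persists under small perturbations of the data in $\mathcal X^3$. In (c) the blow-up data $(u_0,v_0)$, with unrestricted mass, are dense in $\mathcal X^2$ for the $L^1\times L^2$ norm. In (e) both statements hold within the radial class.*

Combined with [22, 3], this answers the questions of Wang and Wang in the physical dimensions. In every planar domain, all solutions with $D=D_m$ are global **if and only if** $m>1$. In every three-dimensional domain, the threshold $4/3$ cannot be lowered. By (d), the hypothesis $D(s)\ge k_Ds^{m-1}$ of [2, 22] also fails to prevent blow-up at the endpoint $m=4/3$.

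Define $G\ge0$ by $G''(s)=D(s)/s$ and $G(1)=G'(1)=0$. The energy of (KS) is
$$F(u,v)=\int_\Omega\Big(G(u)-uv+\tfrac12|\nabla v|^2+\tfrac12v^2\Big).$$

**Theorem 2.** *Consider (KS) in an arbitrary smooth bounded domain, and let $T>0$.*

*(a) Let $n=2$ and $D\equiv1$. For $M,R,\eta>0$ there is $K$ with the following property. If $\int_\Omega u_0=M$, $F(u_0,v_0)\le-K$, and*
$$\int_{\Omega\cap(B_R(x)\cup B_R(x'))}u_0\le8\pi-\eta\qquad\text{for all }x,x'\in\overline\Omega,\tag{1.1}$$
*then the solution blows up before time $T$. For every $M>4\pi$, such data exist for suitable $R,\eta$.*

*(b) Let $n\ge3$ and $D=D_m$ with $2-\frac2{n-1}<m<2-\frac2n$. For $\Lambda>0$ there is $K$ such that the solution blows up before time $T$ whenever $\int_\Omega(u_0+v_0)\le\Lambda$ and $F(u_0,v_0)\le-K$. Such data exist for every prescribed mass $\int_\Omega u_0\in(0,\Lambda)$.*

Condition (1.1) is automatic when $M<8\pi$. The values $4\pi$ and $2-2/n$ are sharp by the boundedness results above.

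The paper does not settle the case $n=3$, $m\le1$ without symmetry, the exact diffusivity $D_{4/3}$, or (MN) for $n\ge4$.

### Method

We follow Winkler's strategy [23] of bounding the negative energy by a sublinear function of the dissipation. Three further ingredients are needed.

1. We weight the energy by $1/w$. In three dimensions, the resulting errors are absorbed after adding a multiple of $\|w_t\|_{H^1}^2$. In two dimensions, a Li–Yau inequality gives the main error a favourable sign.
2. For $n\ge3$, most of the Dirichlet energy lies in a set with short coordinate projections. There is a small vector field whose derivative is almost the identity on that set, and we use it in a Pohozaev identity. Its construction is in the spirit of the Lipschitz functions adapted to null sets in [1].
3. For $n=2$, we integrate the symmetrized virial identity, familiar from parabolic–elliptic problems [15, 17], over all scales. This gives a pointwise bound on the potential with the sharp constant.

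## 2. A weighted energy

Integrals are over $\Omega$ unless indicated otherwise. Positive constants $c,C$ may depend on $\Omega,D,\chi,\|\varphi\|_\infty$ and on the bounds explicitly assumed, but not otherwise on the solution. We write $A=1-\Delta$ with Neumann conditions and $S(t)=e^{-tA}$. The Hardy–Littlewood maximal function of $f$, extended by zero, is $\mathcal Mf$.

In (MN) we replace $(v,w)$ by $(\chi v,\chi w)$. The last two equations are unchanged, and the first becomes
$$u_t=\nabla\cdot J-bu+\varphi,\qquad J=\nabla P(u)-u\nabla v,\qquad P(s)=\int_0^sD,\qquad b=1+\frac w\chi .$$
The condition in Theorem 1(a) becomes $M\max_{\partial\Omega}w_0>4\pi$. System (KS) consists of the first two equations with $w\equiv1$ and $b=\varphi=0$.

For both systems, set
$$a=\frac1w,\qquad \ell=\|\nabla\ln w\|_\infty,\qquad V=A^{-1}(uw),\qquad q=v-V=-A^{-1}v_t,$$
$$E=\int a(|\nabla v|^2+v^2),\qquad \mathcal D=\int\frac{|J|^2}u+\int av_t^2,\qquad F=\int G(u)-\int uv+\frac12E .$$
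Testing $v_t+Av=uw$ with $av$ gives
$$\int uv=E+\int v\nabla a\cdot\nabla v+\int avv_t.\tag{2.1}$$

**Lemma 3.** *For (KS), $F'=-\mathcal D$. For (MN), with $\beta=\|b\|_\infty$,*
$$F'\le-\frac12\mathcal D+\Big[2(\ell+\beta)^2-\frac12\min_{\overline\Omega}\frac{w_t}w\Big]E+C(\beta+\|u\|_1).\tag{2.2}$$

*Proof.* Since $J=u\nabla(G'(u)-v)$,
$$\frac d{dt}\int(G(u)-uv)=-\int\frac{|J|^2}u+\int(\varphi-bu)(G'(u)-v)-\int uv_t.$$
Since $Av=uw-v_t$,
$$\frac12E'=\int uv_t-\int av_t^2-\int v_t\nabla a\cdot\nabla v-\frac12\int\frac{w_t}w\,a(|\nabla v|^2+v^2).$$
Adding these proves the claim for (KS).

All diffusivities in Theorem 1 satisfy $G'(s)\le C(1+s)$ and $sG'(s)\ge-C$. So the source term is at most $\beta\int uv+C(\beta+\|u\|_1)$. By (2.1) and Young's inequality,
$$\beta\int uv\le\frac14\int av_t^2+\big(\beta(1+\ell)+\beta^2\big)E,\qquad \Big|\int v_t\nabla a\cdot\nabla v\Big|\le\frac14\int av_t^2+\ell^2E.$$
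As $\beta\ge1$, (2.2) follows. ∎

**Lemma 4.** *Consider (MN) with $n\in\{2,3\}$ and*
$$\|u_0\|_1+\|v_0\|_2+\|w_0\|_{C^3}+\|1/w_0\|_\infty\le\Lambda.\tag{2.3}$$
*Then for $t<\min\{1,T_{\max}\}$,*
$$\|u\|_1+\|w\|_\infty+\|a\|_\infty+\|v\|_2+\|V\|_2+\|w\|_{H^2}+\|w_t\|_2\le C.$$

*Proof.* We have $\frac d{dt}\int u\le\int\varphi$ and $w\ge e^{-t}\min w_0$. Applying Duhamel's formula twice gives
$$w(t)=S(t)w_0+tS(t)v_0+\int_0^t(t-s)S(t-s)(uw)(s)\,ds.\tag{2.4}$$
The standard smoothing estimates for $S$ yield
$$\|w(t)\|_\infty\le C+C\int_0^t(t-s)^{1-n/2}\|w(s)\|_\infty\,ds.$$
The kernel is integrable, so Gronwall's lemma bounds $w$, and hence $\|uw\|_1$.

For $\tau\le1$, both $S(\tau)$ and $\tau AS(\tau)$ map $L^1$ to $L^2$ with norm at most $C\tau^{-n/4}$. This bounds $\|v\|_2$ and $\|Aw\|_2$. Finally, $w_t=v-Aw$, and $A^{-1}$ is bounded from $L^1$ to $L^2$. ∎

In particular, $T_{\max}<1$ forces $u$ to blow up. We shall also use the following elementary fact.

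**ODE principle.** Let $y$ be continuous on $[0,T_1)$ and locally absolutely continuous on $(0,T_1)$. Suppose that $y'\ge cy^\sigma-C$ almost everywhere on $\{y\ge0\}$, where $\sigma>1$. If $y(0)$ is large, then $T_1\le C'y(0)^{1-\sigma}$.

## 3. Dimensions $n\ge3$

### 3.1. A Pohozaev inequality

For $0<r\le1$, call a set *$r$-thin* if it is a countable union of open balls whose radii sum to at most $5r$.

**Lemma 5.** *If $\mathcal B$ is $r$-thin, there is a Lipschitz vector field $X$ on $\overline\Omega$, tangent to $\partial\Omega$, such that*
$$|X|\le Cr,\qquad|\nabla X|\le C,\qquad\operatorname{div}X\le n+Cr\quad\text{a.e. in }\Omega,$$
*and $|\nabla X-I|\le Cr$ a.e. in $\mathcal B\cap\Omega$. The constant depends only on $\Omega$.*

*Proof.* Fix a finite open cover $\{O_k\}$ of $\overline\Omega$ with smooth bi-Lipschitz coordinates $\Psi_k$ on $\overline{O_k}$ that map $O_k\cap\partial\Omega$ into $\{y_n=0\}$. Fix a subordinate partition of unity $\zeta_k\ge0$.

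Let $I_{k,i}$ be the projection of $\Psi_k(\mathcal B\cap O_k)$ onto the $i$-th axis. It is open and has length at most $Cr$. Define
$$(Y_k)_i(y)=\int_0^{y_i}\mathbf 1_{I_{k,i}}(s)\,ds,\qquad X=\sum_k\zeta_k\,(\Psi_k')^{-1}\,Y_k\circ\Psi_k .$$
Then $|Y_k|\le Cr$. Since $(Y_k)_n=0$ on $\{y_n=0\}$, the field $X$ is tangent to $\partial\Omega$.

The matrix $\nabla Y_k$ is diagonal with entries in $[0,1]$, and it equals $I$ on $\Psi_k(\mathcal B\cap O_k)$. All the claims now follow from
$$\nabla X=\sum_k\zeta_k(\Psi_k')^{-1}(\nabla Y_k\circ\Psi_k)\Psi_k'+O(r).\qquad∎$$

In the next two lemmas we work at a fixed time and assume $\|u\|_1+\|w\|_\infty+\|a\|_\infty\le C$. Put $p_n=2-\frac2{n-1}$, so that $p_3=1$.

**Lemma 6.** *Let $m>p_n$ and $\frac{p_n-1}{m-1}<\gamma<1$. For each $r\in(0,1]$ there is an $r$-thin set $\mathcal B$ with*
$$\int_{\Omega\setminus\mathcal B}|\nabla V|^2\le Cr^{-2/(n-1)}\Big(1+\int u^m\Big)^\gamma .$$

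*Proof.* Let $f=uw$, and consider all balls $B_s(x)$ with $\int_{B_s(x)}f>s\|f\|_1/r$. By Vitali's lemma they are covered by the fivefold enlargements of a disjoint subfamily. The radii in this subfamily sum to at most $r$. Let $\mathcal B$ be the union of the enlarged balls.

For $x\in\Omega\setminus\mathcal B$ and all $s>0$,
$$\int_{B_s(x)}f\le C\min\{s^n\mathcal Mu(x),\,s/r\}.$$
The gradient of the Neumann Green function of $A$ is bounded by $C|x-y|^{1-n}$. As in Hedberg [9], we split the following integral where the two bounds agree:
$$|\nabla V(x)|\le C\int_0^\infty s^{-n}\Big(\int_{B_s(x)}f\Big)ds\le Cr^{-1/(n-1)}\,\mathcal Mu(x)^{(n-2)/(n-1)}.$$

Let $\sigma=1+\gamma(m-1)\in(p_n,m)$. The maximal theorem and Hölder's inequality give
$$\int(\mathcal Mu)^{p_n}\le C\Big(1+\int u^\sigma\Big)\le C\Big(1+\int u^m\Big)^\gamma.\qquad∎$$

**Lemma 7.** *Let $Z\ge2+E+\mathcal D$ and $N=1+\|v\|_2+\|q\|_2$. For every $r$-thin set $\mathcal B$,*
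$$\frac{n-2}2E\le(n+Cr)\int P(u)+C\Big[\int_{\Omega\setminus\mathcal B}|\nabla V|^2+N\sqrt Z+r\sqrt{ZE}+r\ell E\Big].$$

*Proof.* Take $X$ from Lemma 5 and set $Y=aX$. Multiply $a\Delta v=a(v+v_t)-u$ by $X\cdot\nabla v$, use $-u\nabla v=J-\nabla P(u)$, and integrate by parts. The boundary terms vanish because $X\cdot\nu=\partial_\nu v=0$. We obtain
$$\int\Big[\frac12|\nabla v|^2\operatorname{div}Y-(\nabla Y\,\nabla v)\cdot\nabla v\Big]=\int P(u)\operatorname{div}X+\int X\cdot J+\int a(v+v_t)X\cdot\nabla v.$$
The left side is at least
$$\frac{n-2}2\int a|\nabla v|^2-C\int_{\Omega\setminus\mathcal B}|\nabla v|^2-Cr(1+\ell)E.$$
Since $\|J\|_1\le C\sqrt{\mathcal D}$, the right side is at most $(n+Cr)\int P(u)+Cr(\sqrt Z+\sqrt{ZE})$.

To conclude, use $v=V+q$, $E\le\sqrt{ZE}$, $\int av^2\le CN\sqrt Z$, and
$$\|q\|_{H^1}^2=-\int qv_t\le CN\sqrt Z.\tag{3.1}$$
∎

### 3.2. The criterion in Theorem 2(b)

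Let $Z=2+E+\mathcal D$, and consider a time at which $F\le0$. Both $v$ and $q$ are bounded in $L^1$ and have $H^1$ norm at most $\sqrt Z$. Nash's inequality therefore gives $N\sqrt Z\le CZ^{(n+1)/(n+2)}$. Also $\int G(u)\le\int uv\le CZ$, so $\int u^m+\int P(u)\le CZ$.

Apply Lemmas 6 and 7 with $r=Z^{-(1-\gamma)/2}$ and $\ell=0$. For some $\theta\in(0,1)$ this gives
$$\frac12E\le\frac n{n-2}\int P(u)+CZ^\theta.$$
As $s\to\infty$ we have $G(s)/P(s)\to\frac1{m-1}>\frac n{n-2}$. Hence, by (2.1),
$$F\ge\int\Big(G-\frac n{n-2}P\Big)(u)-CZ^\theta\ge c\int P(u)-CZ^\theta .$$
It follows that $E+|F|\le CZ^\theta$, and so $Z\le C(1+\mathcal D)$. Thus $y=-F$ satisfies $y'=\mathcal D\ge cy^{1/\theta}-C$, and the ODE principle applies. ∎

### 3.3. The three-dimensional May–Nowak system

**Proposition 8.** *Assume one of the settings (c), (d), (e) of Theorem 1, with radial data in (e). Given $\Lambda$ and $T$, there is $K$ such that (2.3) and*
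$$F(0)+\|v_0-Aw_0\|_{H^1}^2\le-K$$
*imply blow-up before time $T$.*

*Proof.* We work on $t<\min\{1,T_{\max}\}$ and use Lemma 4 throughout. In particular, $N\le C$.

The function $z=w_t$ solves $z_t+Az=v_t$ with $z(0)=v_0-Aw_0\in H^1$. By linear $L^2$ theory, $\|w_t\|_{H^1}^2$ is absolutely continuous on compact subintervals of $[0,T_{\max})$, and
$$\frac d{dt}\|w_t\|_{H^1}^2\le\|v_t\|_2^2-\|Aw_t\|_2^2.\tag{3.2}$$
At almost every time we may therefore define
$$Z=2+E+\mathcal D+\|Aw_t\|_2^2,\qquad\mathcal R=E^{3/4}+Z^{1/2}.$$

*Step 1: bounds on the weight.* We have $\|w_t\|_{H^1}^2=\int w_tAw_t\le CZ^{1/2}$ and $\|w\|_{H^3}\le C\|v-w_t\|_{H^1}$. Apply Agmon's inequality $\|g\|_\infty^2\le C\|g\|_{H^1}\|g\|_{H^2}$ to $w_t$ and to $\nabla w$. This gives
$$\|w_t\|_\infty\le CZ^{3/8},\qquad\ell^2\le C(E^{1/2}+Z^{1/4}).\tag{3.3}$$
Moreover,
$$\Big|\int v\nabla a\cdot\nabla v\Big|\le C\|v\|_3\|\nabla w\|_6\|\nabla v\|_2\le CE^{3/4}.$$
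So (2.1) yields
$$\Big|F-\int G(u)+\frac12E\Big|\le C\mathcal R.\tag{3.4}$$

*Step 2: whenever $F\le0$,*
$$E\le CZ^{5/9}\qquad\text{and}\qquad-F\le CZ^{1/2}.\tag{3.5}$$
By (3.4) and $P(s)\le C(1+s+G(s))$,
$$\int G(u)+\int P(u)\le C(E+\mathcal R)\le CZ.$$
Take $r=(1+E)^{-1/2}$. There is an $r$-thin set $\mathcal B$ with
$$\int_{\Omega\setminus\mathcal B}|\nabla V|^2\le Cr^{-1}Z^{1/8}.$$
In cases (c) and (d) this is Lemma 6 with $\gamma=1/8$, where $m=4/3$ in (d). In case (e) the solution is radial, so $|\nabla V|\le C|x|^{-2}$ and $\mathcal B=B_r(0)$ works.

Young's inequality gives $r^{-1}Z^{1/8}\le C\mathcal R$. By (3.3) and the bound on $\int P(u)$, each of $r\ell E$, $r\sqrt{ZE}$ and $r\int P(u)$ is also at most $C\mathcal R$. Lemma 7 and (3.4) now give
$$\frac12E\le3\int P(u)+C\mathcal R,\qquad\int(G-3P)(u)\le F+C\mathcal R.\tag{3.6}$$

In cases (c) and (e), $G-3P\ge cP-C(1+s)$. Hence $|F|+E\le C\mathcal R$.

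In case (d), note that $G-3P$ depends linearly on $D$. The part $D_{4/3}$ contributes $O(1+s)$. The part $D_{13/10}$ contributes a term asymptotic to a positive multiple of $s^{13/10}$. Thus $|F|+\int u^{13/10}\le C\mathcal R$. By (3.1), the Sobolev inequality and interpolation with $L^1$,
$$E\le C\|u\|_{6/5}^2+C\sqrt Z\le C\Big(\int u^{13/10}\Big)^{10/9}+C\sqrt Z\le C\mathcal R^{10/9}.$$

In all three cases, $E\le C(E^{5/6}+Z^{5/9})$ and $-F\le C\mathcal R$. These imply (3.5).

*Step 3: conclusion.* Fix a constant $\delta\in(0,1]$ with $\delta\le a/4$, and put $y=-F-\delta\|w_t\|_{H^1}^2$. Then $y(0)\ge K$.

Where $y\ge0$ we have $F\le0$. There, by (2.2), (3.2), (3.3) and (3.5),
$$y'\ge cZ-C(1+\ell^2+\|w_t\|_\infty)(1+E)\ge cZ-CZ^{3/8+5/9}.$$
Since $\frac38+\frac59=\frac{67}{72}<1$ and $y\le-F\le CZ^{1/2}$, we get $y'\ge cy^2-C$. The ODE principle finishes the proof. ∎

### 3.4. Initial data

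Fix $\bar u,\bar v\in\mathcal X$, a point $x_0\in\Omega$, and a radial function $0\le\psi\in C_c^\infty(B_1)$ of integral one. In case (e), take $\bar u,\bar v$ radial and $x_0=0$. For small $\varepsilon$, put $\psi_\varepsilon(x)=\psi((x-x_0)/\varepsilon)$ and
$$u_0=\bar u+M_1\varepsilon^{-n}\psi_\varepsilon,\qquad v_0=\bar v+\alpha\psi_\varepsilon.$$

Suppose that $G(s)\le C(1+s^k)$. Then $F(0)$, and for (MN) also $F(0)+\|v_0-Aw_0\|_{H^1}^2$, is at most
$$C(\bar u,\bar v)+CM_1^k\varepsilon^{-n(k-1)}+C\alpha^2\varepsilon^{n-2}-cM_1\alpha.\tag{3.7}$$

Except in case (d), we can take $k\in(1,2-2/n)$. Choose $\alpha=\varepsilon^{-\lambda}$ with $n(k-1)<\lambda<n-2$. Then (3.7) tends to $-\infty$ as $\varepsilon\to0$, for every $M_1>0$.

In case (d), take $k=4/3$ and $\alpha=\sqrt{M_1}/\varepsilon$. The last three terms of (3.7) equal $(CM_1^{4/3}+CM_1-cM_1^{3/2})/\varepsilon$. This tends to $-\infty$ if $M_1$ is large.

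In all cases $\alpha\psi_\varepsilon\to0$ in $L^1$, and also in $L^2$ when $n=3$. So $\Lambda$ stays fixed and the criteria apply for small $\varepsilon$. Choosing $\int\bar u+M_1=M$ prescribes the mass, and choosing $M_1$ small gives density. The criteria can be met with strict inequalities, so they persist under small perturbations. This proves Theorem 1(c)–(e) and Theorem 2(b). ∎

## 4. A pointwise estimate in the plane

From now on $n=2$. In this section $f\ge0$ is bounded and $V=A^{-1}f$. Constants depend on an upper bound for $\|f\|_1$.

**Charts.** Fix finitely many maps $\Phi:\overline{B_2}\to\overline\Omega$ such that the sets $\Phi(B_{1/2})$ cover $\overline\Omega$ and each $\Phi$ is of one of two types:

- a similarity onto a closed disc in $\Omega$;
- a *folding map* $\Phi(y)=\phi(y_1,|y_2|)$, where $\phi$ is a smooth conformal embedding of the closed upper half-disc that maps the diameter into $\partial\Omega$.

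Folding maps exist near every boundary point by the Riemann mapping theorem and its boundary regularity.

The function $\omega=|\det\Phi'|$ is Lipschitz and bounded below. Put $\rho=\omega\,f\circ\Phi$ on $B_2$, extend it by zero, and let $U=\frac1{2\pi}\ln\frac1{|\cdot|}*\rho$. By conformal invariance and the Neumann condition,
$$-\Delta(V\circ\Phi)=\rho-\omega\,V\circ\Phi\quad\text{weakly in }B_2.$$
Since $\|V\|_4+\|U\|_{L^4(B_2)}\le C\|f\|_1$, interior regularity gives
$$\|V\circ\Phi-U\|_{C^1(\overline{B_1})}\le C\|f\|_1.\tag{4.1}$$

For $x=\Phi(z)$ with $z\in B_{1/2}$, set $\mu(r)=\int_{B_r(z)}\rho$. We have
$$\overline\Omega\cap B_{cr}(x)\subset\Phi(B_r(z))\subset B_{Cr}(x)\qquad(r\le1/2).\tag{4.2}$$
Consequently,
$$\mu(r)\le Cr^2\mathcal Mf(x),\qquad V(x)\le C+\frac1{2\pi}\int_0^{1/4}\mu(r)\frac{dr}r.\tag{4.3}$$

**Lemma 9.** *Let $p,f\in C^1(\overline\Omega)$ with $0\le p\le f$, and put*
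$$j=\nabla p-f\nabla V,\qquad\iota(r)=\int_{B_{2r}(z)}|y-z|\,|j(\Phi(y))|\,dy.$$

*(i) If $p=f$, then for $0\le r_1<r_2\le1/4$,*
$$\int_{r_1}^{r_2}\mu\,|\mu-8\pi|\frac{dr}r\le C+C\int_{r_1}^{r_2}\iota(r)\frac{dr}r.\tag{4.4}$$
*Moreover, throughout $\Omega$,*
$$V\le2\ln(1+\mathcal Mf)+C\ln(2+\|j\|_1).\tag{4.5}$$

*(ii) If $\|p\|_\sigma\le C$ for some $\sigma>1$, then $V\le C\ln(2+\|j\|_1)$.*

*Proof.* Let $\tilde p=\omega\,p\circ\Phi$. By (4.1),
$$|\nabla\tilde p-\rho\nabla U|\le C(|j|+f)\circ\Phi\quad\text{a.e. in }B_1.$$
For $r\le1/4$, test $\nabla\tilde p-\rho\nabla U$ with $X(y)=(y-z)\zeta(|y-z|/r)$. Here $\zeta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Symmetrizing the term containing $\nabla U$ gives
$$\frac1{4\pi}\iint k(y,y')\rho(y)\rho(y')\,dy\,dy'=\int_{B_1}\tilde p\operatorname{div}X+O(r+\iota(r)),\tag{4.6}$$
where
$$k(y,y')=\frac{(X(y)-X(y'))\cdot(y-y')}{|y-y'|^2}.$$

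The kernel $k$ equals $1$ if both points lie in $B_r(z)$, and it vanishes if neither lies in $B_{2r}(z)$. It always satisfies $|k|\le Cr/\max\{|y-z|,|y'-z|\}$. Hence
$$\iint k\,\rho\rho=\mu(r)^2+O\big(\mu(2r)\tau(r)\big),\qquad\tau(r)=\int_{|y-z|\ge r}\frac r{|y-z|}\rho(y)\,dy.$$
By Fubini's theorem,
$$\int_0^\infty\tau(r)\frac{dr}r=\int_{B_2}\rho\le C.$$
Note also that $\iota(r)\le Cr\|j\|_1$. Put $\delta=\frac1{4(1+\|j\|_1)}$.

(i) Here $\int\tilde p\operatorname{div}X=2\mu(r)+O(\tau(r))$. So (4.6) gives
$$\mu|\mu-8\pi|\le C(\tau+r+\iota),$$
which proves (4.4). In particular, $\int_0^\delta(\mu-8\pi)_+\frac{dr}r\le C$. The range $\delta<r<1/4$ contributes at most $C\ln(2+\|j\|_1)$ to (4.3). Finally, splitting at $r=(1+\mathcal Mf(x))^{-1/2}$ gives
$$\int_0^{1/4}\min\{\mu,8\pi\}\frac{dr}r\le C+4\pi\ln(1+\mathcal Mf(x)).$$
Now (4.5) follows from (4.3).

(ii) Hölder's inequality gives $\int\tilde p\operatorname{div}X\le Cr^{c}$ for some $c\in(0,1]$. Since $\mu(2r)\le\mu(r)+2\tau(r)$, (4.6) implies
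$$\mu(r)\le C\big(\tau(r)+r^{c/2}+(r\|j\|_1)^{1/2}\big).$$
Thus $\int_0^\delta\mu\,\frac{dr}r\le C$, and (4.3) gives the claim. ∎

We write
$$H(f)=2+\int f\ln(1+f).$$
When $D\equiv1$, this differs from $\int G(f)$ by a bounded amount. The classical $L\log L$ estimate states that $\int\mathcal Mf\le CH(f)$. Apply Jensen's inequality, for the measure $f\,dx/\|f\|_1$, to $\ln\frac{1+\mathcal Mf}{1+f}$. This gives
$$\int f\ln(1+\mathcal Mf)\le H(f)+C\ln H(f).\tag{4.7}$$

## 5. The planar May–Nowak system

The next lemma is a Li–Yau inequality [13] with the sharp leading constant and no convexity assumption. The use of a boundary weight follows [21].

**Lemma 10.** *There are $t_0,C>0$, depending only on $\Omega$, such that*
$$\partial_t\big(tS(t)f\big)\ge-Ct^{1/4}S(t)f$$
*for all continuous $f\ge0$ and $0<t\le t_0$.*

*Proof.* It suffices to prove this with $g=e^{t\Delta}f$ in place of $S(t)f$. By approximation we may assume that $g$ is smooth and positive up to $t=0$. Let $h=\ln g$. The Neumann condition gives $\partial_\nu|\nabla h|^2\le\kappa|\nabla h|^2$ with $\kappa=\kappa(\Omega)>0$.

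For small $\varepsilon$, put
$$\xi=1-2\varepsilon+\varepsilon\,\vartheta\big(\kappa\operatorname{dist}(x,\partial\Omega)/\varepsilon\big).$$
Here $\vartheta:[0,\infty)\to[0,1]$ is smooth, $\vartheta(s)=s$ near $0$, and $\vartheta=1$ on $[2,\infty)$. Then $\partial_\nu\xi=-\kappa$, $|\nabla\xi|\le C$ and $|\Delta\xi|\le C/\varepsilon$. Thus $\Theta=\xi|\nabla h|^2-h_t$ satisfies $\partial_\nu\Theta\le0$.

Let $\mathcal L=\Delta+2\nabla h\cdot\nabla-\partial_t$. We have $\mathcal Lh_t=0$ and $\mathcal L|\nabla h|^2=2|\nabla^2h|^2\ge(\Delta h)^2$. Therefore
$$\begin{aligned}\mathcal L\Theta&=2\xi|\nabla^2h|^2+4\nabla^2h(\nabla\xi,\nabla h)+(\Delta\xi+2\nabla h\cdot\nabla\xi)|\nabla h|^2\\&\ge(1-3\varepsilon)(\Delta h)^2-C\varepsilon^{-1}|\nabla h|^2-C|\nabla h|^3.\end{aligned}$$
Now $-\Delta h=\Theta+(1-\xi)|\nabla h|^2$. Where $\Theta\ge0$, we thus have $(\Delta h)^2\ge\Theta^2+\varepsilon^2|\nabla h|^4$, and hence
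$$\mathcal L\Theta\ge(1-3\varepsilon)\Theta^2-C\varepsilon^{-6}.$$
The maximum principle gives
$$-h_t\le\Theta\le\frac1{(1-3\varepsilon)t}+C\varepsilon^{-3}.$$
For a given small $t$, choose $\varepsilon=t^{1/4}$. Then $1+th_t\ge-Ct^{1/4}$, which is the claim. ∎

**Proposition 11.** *Let $n=2$, $D=D_m$ with $m\le1$, and $\|w_0\|_{C^3}+\|1/w_0\|_\infty\le\Lambda_0$. There is $L=L(\Lambda_0)$ with the following property. For all $\Lambda,T>0$ there is $K$ such that*
$$v_0\ge L,\qquad\|u_0\|_1+\|v_0\|_8\le\Lambda,\qquad F(0)\le-K$$
*imply that the solution of (MN) blows up before time $T$.*

*Proof.* Let $Z=2+E+\mathcal D$.

*Step 1: the weight dissipates $E$.* By Lemma 4 and the smoothing estimates, the last two terms in (2.4) have $C^1$ norm at most $Ct^{3/8}$. So for $t<\min\{t_1,T_{\max}\}$, with $t_1=t_1(\Lambda,\Lambda_0)$ small,
$$\|w\|_\infty+\ell+\beta\le C_0,$$
where $C_0$ depends on $\Lambda_0$ but **not** on $\Lambda$.

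Differentiate (2.4) in time, and apply Lemma 10 to $v_0-L$ and to $uw$. Using $\|S(t)\|_{L^8\to L^\infty}\le Ct^{-1/8}$ and $\|S(t)\|_{L^1\to L^\infty}\le Ct^{-1}$, we find
$$w_t\ge-\|Aw_0\|_\infty+L(1-t)e^{-t}-Ct^{1/8}-C\int_0^t(t-s)^{-3/4}ds.$$
After decreasing $t_1$, the right side is at least $L/2-\|Aw_0\|_\infty-1$. Fix $L=L(\Lambda_0)$ so that this exceeds $(4C_0^2+2)C_0$. The bracket in (2.2) is then at most $-1$, and so
$$F'\le-\tfrac12Z+C\qquad(t<\min\{t_1,T_{\max}\}).\tag{5.1}$$

*Step 2: $-F\le C\sqrt Z$ whenever $F\le0$.* By (2.1), Lemma 4 and $\|q\|_\infty\le C\|q\|_{H^2}\le C\sqrt Z$,
$$F\ge\int G(u)-\frac12\int uV-C\sqrt Z.\tag{5.2}$$
We apply Lemma 9 with $f=uw$ and $p=wP(u)$. Then
$$j=wJ+P(u)\nabla w+f\nabla q.$$
Since $\int f|\nabla q|=\langle V,|\nabla q|\rangle_{H^1}\le CZ$, we have $\|j\|_1\le CZ$.

If $m<1$, then $P(s)\le C(1+s)^{1/\sigma}$ for some $\sigma>1$. Lemma 9(ii) gives $\int uV\le C\ln Z$.

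If $m=1$, then $p=f$. Also $H(u)\le\int uv+C\le CZ$, because $F\le0$. By (4.5) and (4.7),
$$\frac12\int uV\le\int G(u)+C\ln Z.$$

In both cases (5.2) proves the claim.

By Steps 1 and 2, $y=-F$ satisfies $y'\ge cy^2-C$ where $y\ge0$. The ODE principle gives $T_{\max}<\min\{t_1,T\}$ for large $K$. ∎

**Proof of Theorem 1(a), (b).** Fix $x_0\in\partial\Omega$ and $M_1\in(0,M)$. In case (a), choose them so that $M_1w_0(x_0)>4\pi$. With $\Omega_\varepsilon=\Omega\cap B_\varepsilon(x_0)$, put
$$u_\varepsilon=\frac{M-M_1}{|\Omega|}+M_1\frac{\mathbf 1_{\Omega_\varepsilon}}{|\Omega_\varepsilon|},\qquad v_\varepsilon=L+1+\alpha\min\Big\{\ln\frac1\varepsilon,\ \ln_+\frac1{|x-x_0|}\Big\}.\tag{5.3}$$
The norms $\|v_\varepsilon\|_8$ are bounded.

The arc $\Omega\cap\partial B_r(x_0)$ has length $\pi r+O(r^2)$. So for $m=1$ the energy of these data is
$$\Big(2M_1-\alpha M_1+\frac{\pi\alpha^2}{2w_0(x_0)}\Big)\ln\frac1\varepsilon+O(1).$$
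For $\alpha=4$ this tends to $-\infty$. If $m<1$, then $G(s)\le C(1+s)$ and the term $2M_1$ is absent, so any small $\alpha>0$ works.

Finally, apply $e^{\delta\Delta}$ to both functions, with $\delta=\delta(\varepsilon)$ small. This produces data in $\mathcal X$. It preserves the mass and the lower bounds, and it does not increase the $L^8$ norm. It changes the energy arbitrarily little, because the energy is continuous on $L^2\times H^1$. For small $\varepsilon$, Proposition 11 applies to these data and to all nearby data. ∎

## 6. The planar Keller–Segel system

Let $D\equiv1$. System (KS) does not dissipate $E$, so we need an estimate involving $\mathcal D$ alone. A radial logarithmic estimate on a disc, also based on splitting off a core of critical mass, is given in [24].

**Proposition 12.** *If $\int u=M$ and $u$ satisfies (1.1) at a given time, then at that time*
$$F\ge-C\ln(2+\mathcal D),\qquad C=C(\Omega,M,R,\eta).$$

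*Proof.* We may assume $R,\eta\le1$. The form $Q(f,g)=\int fA^{-1}g$ is symmetric and positive definite. Completing the square gives
$$F=\int G(u)-\tfrac12Q(u,u)+\tfrac12\|q\|_{H^1}^2.$$
So it suffices to bound $F_0=H(u)-\frac12Q(u,u)$ from below.

*Step 0: three estimates.* Let $0\le f\le u$. Each chart is Lipschitz and at most two-to-one. Hence (4.1) shows that the Green function of $A$ is at most $\frac1\pi\ln_+\frac1{|x-x'|}+C$.

The logarithmic Hardy–Littlewood–Sobolev inequality [6] states that, with $m_f=\int f$,
$$\frac2{m_f}\iint f(x)f(x')\ln\frac1{|x-x'|}\le\int f\ln f+m_f(1+\ln\pi-\ln m_f).$$
It follows that
$$Q(f,f)\le\frac{m_f}{2\pi}H(f)+Cm_f.\tag{6.1}$$

Next, suppose that $\int_{B_s(x)}f\le4\pi\lambda$ for all $x\in\overline\Omega$, where $s,\lambda\le1$. Then
$$A^{-1}f(x)\le C+\frac1\pi\int_0^1\Big(\int_{B_r(x)}f\Big)\frac{dr}r\le2\lambda\ln(1+\mathcal Mf(x))+C\ln\frac2s.$$
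By (4.7),
$$\tfrac12Q(f,f)\le\lambda H(f)+C\ln H(f)+C\ln\tfrac2s.\tag{6.2}$$

Finally, let $d=2+\mathcal D$ and $j=\nabla u-u\nabla V=J+u\nabla q$. Trudinger's inequality and the elementary bound $ts\le t\ln(1+t)+e^s$ give $\int f|\nabla q|\le C\|q\|_{H^2}H(f)$. So for every measurable $O\subset\Omega$,
$$\int_O|j|\le C\sqrt d\,H(u\mathbf 1_O).\tag{6.3}$$

*Step 1: reduction.* Write $h=H(u)$. By (4.5), (4.7) and (6.3), $F_0\ge-C\ln(dh)$. We may therefore assume that $F_0<0$, that $h\ge d$, and that $h$ exceeds a large constant. Then $\|j\|_1\le Ch^{3/2}$.

*Step 2: a core of mass $4\pi$.* Put $s=e^{-c_0h}$ with $c_0>0$ a small constant. Some disc $B_{s^4}(x)$ with $x\in\overline\Omega$ carries mass greater than $2\pi$. Otherwise (6.2) with $\lambda=1/2$ would give $F_0>0$.

Write $x=\Phi(z)$, and use the notation of Section 4 with $f=p=u$. By (4.2), $\mu(r)\ge2\pi$ for $r\ge s^2$. So (4.4) gives
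$$\int_{s^2}^{\sqrt s}|\mu-8\pi|\frac{dr}r\le C+C\sqrt s\,h^{3/2}\le C.$$
The function $\mu$ is nondecreasing, and the intervals $(s^2,s)$ and $(s^{3/4},s^{1/2})$ have logarithmic length comparable to $h$. Therefore
$$|\mu(r)-8\pi|\le C/h\qquad(s\le r\le s^{3/4}).\tag{6.4}$$

Let $O_1=\Phi(B_s(z))$, which lies in $B_R(x)$. If $\Phi$ were injective on $B_s(z)$, then $\int_{O_1}u=\mu(s)>8\pi-\eta$, contrary to (1.1). So $\Phi$ is a folding map and $B_s(z)$ meets the axis. Consequently $B_s(z)\subset\Phi^{-1}(O_1)\subset B_{3s}(z)$, and
$$\int_{O_1}u=\frac12\int_{\Phi^{-1}(O_1)}\rho=4\pi+O(1/h).$$

Put $u_1=u\mathbf 1_{O_1}$, $u_2=u-u_1$ and $h_2=H(u_2)$. By (6.1) and $H(u_1)\le h$,
$$\tfrac12Q(u_1,u_1)\le H(u_1)+C.$$
By (1.1), $u_2$ has mass at most $4\pi-\eta/2$ in every disc of radius $R$ centred in $\overline\Omega$. So (6.2) gives $\frac12Q(u_2,u_2)\le(1-c)h_2+C$. Since $h=H(u_1)+h_2-2$,
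$$F_0\ge ch_2-Q(u_1,u_2)-C.\tag{6.5}$$

*Step 3: the interaction term.* Let $u_3$ be the restriction of $u_2$ to $O_2=\Phi(B_{s^{3/4}}(z))$. By (6.4), $\int u_3\le C/h$. The Cauchy–Schwarz inequality and (6.1) give
$$Q(u_1,u_3)^2\le Q(u_1,u_1)\,Q(u_3,u_3)\le Ch\cdot\frac{h_2}h=Ch_2.$$

If $x'\notin O_2$, then $|x'-x|\ge cs^{3/4}$, whereas $O_1\subset B_{Cs}(x)$. Hence $A^{-1}u_1(x')\le C+C\ln_+\frac1{|x'-x|}$ for such $x'$. By Fubini's theorem, (4.2) and (6.4),
$$Q(u_1,u_2-u_3)\le C+C\int_s^{1/4}(\mu(r)-\mu(s))\frac{dr}r\le C+C\int_s^{1/4}|\mu-8\pi|\frac{dr}r.$$

To estimate the last integral, split $\iota(r)$ into the parts inside and outside $B_{3s}(z)$. By (6.3),
$$\iota(r)\le Csh^{3/2}+Cr\sqrt d\,h_2.$$
By (4.4), the range $s<r<1/(4dh_2)$ therefore contributes at most $C$. The remaining range contributes at most $C\ln(dh_2)$, since $\mu$ is bounded.

Inserting these bounds into (6.5), we obtain
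$$F_0\ge ch_2-C\sqrt{h_2}-C\ln(dh_2)\ge-C\ln d.\qquad∎$$

**Proof of Theorem 2(a).** Let $y=-F$, so that $y'=\mathcal D$ and $y\ge K$. Suppose that $u$ satisfies (1.1) with parameters $(R/2,\eta/2)$ on $[0,t]$. For large $K$, Proposition 12 gives $y'\ge\frac12e^{cy}$ on $(0,t]$. Hence
$$t\le Ce^{-cK},\qquad\int_0^t\sqrt{\mathcal D}=\int_0^t\frac{y'}{\sqrt{\mathcal D}}\le Ce^{-cK/2}.$$

Given two discs of radius $R/2$, choose $0\le\zeta\le1$ equal to $1$ on both, zero outside the concentric discs of radius $R$, and with $|\nabla\zeta|\le2/R$. Then
$$\frac d{dt}\int\zeta u=-\int J\cdot\nabla\zeta\le C\sqrt{\mathcal D}.$$
For large $K$, the two discs therefore carry mass at most
$$8\pi-\eta+Ce^{-cK/2}\le8\pi-\tfrac34\eta .$$
By continuity, (1.1) with parameters $(R/2,\eta/2)$ holds on all of $[0,T_{\max})$. Thus $T_{\max}\le Ce^{-cK}<T$.

It remains to find such data for a given $M>4\pi$. Take the smoothed data (5.3) with $w_0\equiv1$, $L=0$, $\alpha=4$ and $4\pi<M_1<\min\{M,6\pi\}$. They satisfy (1.1) with $\eta=\pi$ and a fixed small $R$, and their energy tends to $-\infty$. ∎
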